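# Nonnegative sectional curvature and the fundamental gap of convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed manifold of nonnegative sectional curvature, every convex domain of diameter $D$, with any convex potential, has Dirichlet gap at least $c(M)/D^2$. The best constant tends to $3\pi^2$ as $D\to0$. With a theorem of Khan and Nguyen, this characterizes nonnegative curvature. We also show that, in dimension at least three, log-concavity of the first eigenfunction fails on every manifold of nonconstant curvature. This disproves Lu's conjecture for complex projective space. The gap theorem rests instead on an integral form of log-concavity. Finally, the constant must depend on the metric, even in positive curvature.

## 1. Introduction

Let $(M^n,g)$ be a connected Riemannian manifold, $n\ge2$. A *convex domain* is a nonempty open set $\Omega$ in which any two points are joined by a minimizing geodesic of $M$ lying in $\Omega$. A *convex potential* is a bounded smooth function $V$ on $\Omega$ with $\nabla^2V\ge0$. We write $D=\operatorname{diam}\Omega$, and
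$$\Gamma(\Omega,V)=\lambda_2-\lambda_1$$
for the gap between the first two Dirichlet eigenvalues of $-\Delta+V$. The *ground state* $u$ is the positive first eigenfunction with $\int u^2=1$.

### Known results

In $\mathbb R^n$, $u$ is log-concave [BL]. This gives $\Gamma\ge c/D^2$ [SWYY], and Andrews and Clutterbuck [AC] proved the sharp bound $\Gamma\ge3\pi^2/D^2$. On the round sphere, log-concavity is due to Lee and Wang [LW], and the bound $3\pi^2/D^2$ to [SWW, HW, DSW1].

In hyperbolic space $D^2\Gamma$ can be arbitrarily small [BC+]. Khan and Nguyen [KN] showed that this happens, with $V=0$, as soon as one sectional curvature is negative.

For variable nonnegative curvature, the known gap bounds restrict either the metric or the domain:

- [OSW] assumes a rolling ball condition.
- [KNTW, KTW] treat positively curved surfaces under conditions on derivatives of the curvature.
- [KST] treats conformal perturbations of the round sphere and sufficiently curved boundaries.
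- Xia [Xi] treats domains in $\mathbb{CP}^2$ with principal curvatures at least $1$. Cho [Ch] treats domains in $\mathbb{CP}^m$ with principal curvatures at least $\sqrt{44/5}$.

Except for [OSW], these works proceed through log-concavity. Lu conjectured that the first eigenfunction of every convex domain in $\mathbb{CP}^m$ is log-concave (see [DSW2]). Partial results are in [Xi, Ch, Hs]. The study of concavity maximum principles on manifolds was begun on the sphere by Langford and Scheuer [LS] and extended to symmetric spaces in [AL]. These principles do not cover eigenfunctions.

### New results

**Theorem A.** *Let $M$ be closed with $\sec\ge0$.*

1. *There is $c(M)>0$ such that $\Gamma(\Omega,V)\ge c(M)/D^2$ for every convex domain $\Omega$ and every convex potential $V$.*
2. *The infimum of $D^2\Gamma(\Omega,V)$ over all such pairs with $D\le\delta$ tends to $3\pi^2$ as $\delta\to0$.*

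Together with [KN], this gives a characterization.

**Corollary.** *A closed manifold has $\sec\ge0$ if and only if $\inf D^2\Gamma(\Omega,0)>0$, where the infimum is over its convex domains.*

The usual route to such a bound is not available.

**Theorem B.** *Suppose that $n\ge3$ and that $M$ does not have constant sectional curvature. Then $M$ contains arbitrarily small convex domains whose ground state, with $V=0$, has a nonconvex superlevel set. If $\sec\ge0$, the domains can be chosen smooth and strictly convex.*

In particular, Lu's conjecture is false in $\mathbb{CP}^m$ for every $m\ge2$. In view of [BL, LW], among nonnegatively curved manifolds of dimension at least three, log-concavity on all small convex domains characterizes constant curvature.

The dependence on $M$ in Theorem A is necessary.

**Theorem C.** *For every $n\ge3$ and $\varepsilon>0$ there are a metric on $S^n$ with $\sec\ge1$ and a smooth strictly convex domain with $D^2\Gamma(\Omega,0)<\varepsilon$.*

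Our constant $c(M)$ comes from compactness and is not explicit. We do not decide whether it can be taken to be $3\pi^2$ on $\mathbb{CP}^m$.

The main tool is Theorem 3 below. It says that the positive part of $\nabla^2\log u$ is exponentially integrable against $u^2$, uniformly over small convex domains, however thin. Section 4 deduces that rescaled limits of such domains are Euclidean problems with convex potentials. Section 5 passes from small domains to all domains. Sections 6 and 7 prove Theorems B and C.

## 2. Preliminaries

In Sections 2–5, $M$ is closed and $\sec\ge0$. Fix $R_0>0$, much smaller than the injectivity radius, such that balls of radius at most $2R_0$ are convex and $\nabla^2d(p,\cdot)^2\ge g$ on $B(p,2R_0)$.

Call a convex domain *regular* if $D\le R_0$, its boundary is smooth, and some $\psi\in C^\infty(\overline\Omega)$ with $\nabla^2\psi>0$ vanishes on $\partial\Omega$.

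**Lemma 1.** *Every convex domain with $D\le R_0$ is an increasing union of relatively compact regular domains.*

*Proof.* The distance to $\partial\Omega$ is concave [CG, Theorem 1.10]. So for $p\in\Omega$, the function $-\log d(\cdot,\partial\Omega)+d(p,\cdot)^2$ is a strictly convex exhaustion function. By [GW] it is uniformly approximated by a smooth strictly convex function. Take sublevel sets. ∎

Along such an exhaustion the eigenvalues converge, and the ground states converge locally uniformly.

Let $Q(\psi)=\int|\nabla\psi|^2+V\psi^2$. If $v$ is an eigenfunction with eigenvalue $\lambda$, or the positive or negative part of one, then for Lipschitz $\chi$,
$$Q(\chi v)-\lambda\int\chi^2v^2=\int|\nabla\chi|^2v^2. \tag{2.1}$$

Put $w=-\log u$ and $\mu=u^2\,\mathrm{vol}$, and write $\|\cdot\|$ for the norm of $L^2(\mu)$. Let $H^1(\mu)=\{f:fu\in H^1_0(\Omega)\}$. This space contains the Lipschitz functions, $C_c^\infty(\Omega)$ is dense in it, and $\|\nabla f\|^2=Q(fu)-\lambda_1\|f\|^2$.

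For a probability measure $\rho=F\mu$, set $\operatorname{Ent}_\mu\rho=\int F\log F\,d\mu$. If $\rho$ is concentrated on a set $A$, then $\operatorname{Ent}_\mu\rho\ge-\log\mu(A)$. Let $\mathcal W_2$ be the quadratic Wasserstein distance. The next lemma is a variant of the HWI inequality of Otto and Villani [OV].

**Lemma 2.** *Let $\Omega$ be regular. Suppose $\nabla^2w\ge-mg$, where $m\ge0$ is bounded and continuous. Suppose also that, for some $\beta>0$,*
$$\int e^{\beta m}d\mu\le e,\qquad \eta:=D^2/\beta\le\tfrac14 .$$
*Let $\rho_0,\rho_1$ have finite entropies $h_0,h_1$, let $\rho_t$ be their displacement interpolation, and put $\epsilon=2\eta(h_0+h_1+1)$. Then*
$$\operatorname{Ent}_\mu\rho_t\le(1-t)h_0+th_1+\epsilon. \tag{2.2}$$
*If $\rho_0=f^2\mu$ with $f\in H^1(\mu)$ and $\|f\|=1$, then $h_0$ is automatically finite and*
$$h_0\le h_1+2\|\nabla f\|\,\mathcal W_2(\rho_0,\rho_1)+\epsilon, \tag{2.3}$$
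$$\operatorname{Ent}_\mu(f^2\mu)\le4D\|\nabla f\|+1,\qquad \beta\int mf^2d\mu\le4D\|\nabla f\|+2. \tag{2.4}$$

*Proof.* We use the following facts from [CMS]; see also [Vi, Chapters 11 and 14]. There is a semiconvex $\varphi$ such that $\rho_t=(T_t)_\#\rho_0$, where $T_t=\exp(t\nabla\varphi)$ moves along minimizing geodesics. The volume densities satisfy $p_0=(p_t\circ T_t)J_t$ almost everywhere. Since $\mathrm{Ric}\ge0$, $\log J_t$ is concave in $t$. Its derivative at $0$ is the Alexandrov Laplacian $\Delta_A\varphi$, which is at most the distributional Laplacian.

Thus $\operatorname{Ent}_\mu\rho_t=\int\ell(t)\,d\rho_0$, where
$$\ell(t)=\log p_0-\log J_t+2w\circ T_t,\qquad \ell''\ge-2D^2\,m\circ T_t .$$
With $m_*=\sup_t\int m\,d\rho_t$, integration gives
$$\operatorname{Ent}_\mu\rho_t\le(1-t)h_0+th_1+\tfrac14D^2m_*.$$
Jensen's inequality gives $\beta\int m\,d\rho\le\operatorname{Ent}_\mu\rho+1$ for every $\rho$. Hence $\beta m_*\le h_0+h_1+1+\frac14D^2m_*$, and so $D^2m_*\le\epsilon$. This proves (2.2).

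For $f\in C_c^\infty(\Omega)$, Taylor's formula gives $h_0\le h_1-\int\ell'(0)\,d\rho_0+D^2m_*$, and
$$-\int\ell'(0)\,d\rho_0=\int(\Delta_A\varphi-2\langle\nabla w,\nabla\varphi\rangle)f^2d\mu\le-2\int f\langle\nabla f,\nabla\varphi\rangle d\mu\le2\|\nabla f\|\mathcal W_2 .$$
This proves (2.3) for such $f$. Since $2\eta<1$, the general case follows by density and Fatou's lemma. Taking $\rho_1=\mu$ gives (2.4). ∎

## 3. Integral log-concavity

**Theorem 3.** *There are $\beta,N,D_0>0$, depending only on $M$ and with $D_0\le R_0$ and $D_0^2\le\beta/4$, such that the following holds. Let $\Omega$ be regular with $D\le D_0$, let $\kappa\ge0$, and let $V\in C^\infty(\overline\Omega)$ satisfy*
$$\nabla^2V\ge\big(2\kappa^2+N(1+\kappa)\big)g .$$
*Then*
$$I:=\int_\Omega\operatorname{tr}\exp\!\big(\beta(\kappa\,\mathrm{Id}+\nabla^2\log u)\big)\,u^2\le\tfrac12 .$$

*Proof.* Put
$$W=\nabla^2w,\qquad S=\exp\!\big(-\tfrac\beta2(W-\kappa)\big),\qquad f=|S|,$$
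so that $I=\|f\|^2$. Let $m\ge0$ be the negative part of the least eigenvalue of $W-\kappa$. Then $\beta m\le2\log_+f$. Constants $C$ below depend only on $M$, and not on $\beta$.

On $\partial\Omega$ we have $\nabla u\ne0$, and $-\nabla^2u$ is positive definite on $T\partial\Omega$. Since $uW=-\nabla^2u+du\otimes du/u$, there is $c_\Omega>0$ with
$$W\ge c_\Omega\,g/d(\cdot,\partial\Omega)\quad\text{near }\partial\Omega. \tag{3.1}$$
So $S$ and its derivatives vanish to infinite order at $\partial\Omega$. This justifies all integrations by parts below.

**Step 1: the equation for $W$.** Let $R_X=\langle R(\cdot,X)X,\cdot\rangle\ge0$ be the Jacobi form, and let $L=\Delta-2\nabla_{\nabla w}$. Differentiate $\Delta w=|\nabla w|^2+\lambda_1-V$ twice and commute derivatives. Since $dw\otimes dw-W=\nabla^2u/u$, we get
$$(LW)(X,X)=2|WX|^2-\nabla^2V(X,X)+\frac2u\langle R_X,\nabla^2u\rangle+2\,\mathrm{Ric}(WX,X)+T(X,X,\nabla w), \tag{3.2}$$
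where $T(X,X,Y)=2(\nabla_X\mathrm{Ric})(X,Y)-(\nabla_Y\mathrm{Ric})(X,X)$.

Choose an orthonormal frame $e_a$ on $\overline\Omega$ with $|\nabla e_a|\le C$. Put $X=Se_a$ in (3.2), sum over $a$, and integrate against $\mu$. The left side becomes
$$-\int\langle\nabla W,\nabla(S^2)\rangle\,d\mu\ge\frac4\beta\int|\nabla S|^2d\mu. \tag{3.3}$$
To see the inequality, work at a point in an eigenbasis of $W$. The derivative of a function of $W$ is obtained by multiplying the entries of $\nabla W$ by divided differences of that function. So (3.3) reduces to $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$.

The last term of (3.2) gives $\int\langle Z,\nabla w\rangle d\mu$, where $Z=\sum_aT(Se_a,Se_a,\cdot)$. This equals $\frac12\int\operatorname{div}Z\,d\mu$, which is at most $C\int(|\nabla S|^2+|S|^2)d\mu$.

**Step 2: the curvature term.** Let $A=\sum_aR_{Se_a}\ge0$. We claim that
$$\int u\langle A,\nabla^2u\rangle\le C\int(|\nabla S|^2+|S|^2)\,d\mu. \tag{3.4}$$
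The point is that $\lambda_1$, which is arbitrarily large on thin domains, does not appear.

For a vector field $Y$ we have
$$\operatorname{div}\big(\nabla_YY-(\operatorname{div}Y)Y\big)=\operatorname{tr}\big((\nabla Y)^2\big)-(\operatorname{div}Y)^2+\mathrm{Ric}(Y,Y).$$
Integrating $\operatorname{div}(u\,(Yu)\,Y)$ and then using this identity gives
$$\begin{aligned}\int u\,\nabla^2u(Y,Y)={}&-\int(Yu+u\operatorname{div}Y)^2\\&+\frac12\int\Big[(\operatorname{div}Y)^2+\operatorname{tr}\big((\nabla Y)^2\big)+\mathrm{Ric}(Y,Y)\Big]u^2 .\end{aligned} \tag{3.5}$$

We apply this to $Y=\sigma e_a$, where $\sigma=(A+\varepsilon|S|^2g)^{1/2}$ and $0<\varepsilon\le1$. We need the bounds
$$|\sigma|\le C|S|,\qquad|\nabla\sigma|\le C(|S|+|\nabla S|), \tag{3.6}$$
uniformly in $\varepsilon$. They express the classical fact that a nonnegative $C^2$ matrix has a Lipschitz square root [PS]. Here is the argument.

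Let $B(t)>0$ satisfy $|B|+|B''|\le C$ for $|t|\le1$. Taylor's formula and positivity give $|B'(0)(v,v)|\le C\,B(0)(v,v)^{1/2}$ for unit vectors $v$. In an eigenbasis of $B(0)$ with eigenvalues $b_i$, polarization gives $|B'_{ij}|\le C\sqrt{b_i+b_j}$. Hence
$$|(\sqrt B)'_{ij}|=\frac{|B'_{ij}|}{\sqrt{b_i}+\sqrt{b_j}}\le C\quad\text{at }t=0.$$
Now $A+\varepsilon|S|^2g$ is a smooth function of the base point and of $S$. It is quadratic in $S$, and it is positive definite for all $S\neq0$ because $\sec\ge0$. At $|S|=1$, apply the estimate along geodesics with $S$ parallel, and along the lines $S+tS'$ with $|S'|=\frac12$. Homogeneity and the chain rule give (3.6).

Now discard the negative square in (3.5), sum over $a$, and let $\varepsilon\to0$. This proves (3.4).

**Step 3: the remaining terms.** An eigenvalue $\tau$ of $W-\kappa$ contributes to the first and fourth terms on the right of (3.2) at most
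$$\big(2\kappa^2+C(1+\kappa)+4\kappa\tau_++3\tau^2\big)e^{-\beta\tau}.$$
For $\tau\ge0$ we have $(4\kappa\tau+3\tau^2)e^{-\beta\tau}\le C_\beta(1+\kappa)$. For $\tau<0$ we have $\tau^2\le4\beta^{-2}\log_+^2f$. Collecting terms, we find $C_1=C_1(M)$ such that
$$\Big(\frac4\beta-C_1\Big)\|\nabla S\|^2+(N-C_1)(1+\kappa)I\le C_\beta(1+\kappa)+\frac{12}{\beta^2}\int f^2\log_+^2f\,d\mu. \tag{3.7}$$
Fix $\beta=1/C_1$.

**Step 4: $I\le1$ implies $I\le\frac12$.** Suppose $I\le1$. Then $\int e^{\beta m}d\mu\le2$, so Lemma 2 applies. For integers $k\ge1$ let $f_k=\min\{(f-e^k)_+,e^k\}$. This function vanishes outside a set of measure at most $e^{-2k}$. So (2.4) gives $k\|f_k\|\le4D\|\nabla f_k\|$, and therefore
$$k^2e^{2k}\mu\{f\ge e^{k+1}\}\le16D^2\int_{\{e^k<f<e^{k+1}\}}|\nabla f|^2d\mu .$$
Summing over $k$ and using $|\nabla f|\le|\nabla S|$, we obtain
$$\int f^2\log_+^2f\,d\mu\le4+144e^4D^2\|\nabla S\|^2 .$$
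For $D_0$ small, the last term is absorbed in (3.7). Then $(N-C_1)I\le C_\beta+48/\beta^2$. So $I\le\frac12$ if $N$ is large.

**Step 5: continuity**, as in [SWYY]. Let $\psi$ be the defining function of $\Omega$, let $B(p,r)\Subset\Omega$, and put
$$\Omega_t=\{x\in\Omega:(1-t)\psi(x)+t(d(p,x)^2-r^2)<0\},\qquad0\le t\le1 .$$
This is a smooth family of regular domains from $\Omega$ to $B(p,r)$. Estimate (3.1) is uniform along it, so $I(\Omega_t)$ is continuous in $t$.

As $r\to0$, the rescaled ground state of $B(p,r)$ converges smoothly to that of the Euclidean ball. Hence $W\ge cr^{-2}g$ on $B(p,r)$, and $I(\Omega_1)\le\frac12$ for small $r$. By Step 4, $I(\Omega_t)$ never lies in $(\frac12,1]$. Thus $I(\Omega_0)\le\frac12$. ∎

In particular, Lemma 2 applies under the hypotheses of Theorem 3, and $W\ge(\kappa-m)g$.

**Corollary 4.** (a) *Under the hypotheses of Theorem 3, $\Gamma\ge2\kappa-8/\beta$.*

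(b) *Let $\Omega$ be any convex domain with $D\le D_0$, and let $V$ be a convex potential with $\nabla^2V\ge Ng$. Then every $\psi\in H_0^1(\Omega)$ with $\int\psi^2=1$ satisfies*
$$\int\psi^2\log(\psi^2/u^2)\le4D\,(Q(\psi)-\lambda_1)^{1/2}+1 .$$

*Proof.* (a) The quotient $\phi$ of the second and first eigenfunctions is smooth on $\overline\Omega$ [SWYY] and satisfies $L\phi=-\Gamma\phi$. Normalize $f=|\nabla\phi|$ by $\|f\|=1$, and integrate the Bochner formula for $L$ against $\mu$. There is no boundary term, since $u=0$ on $\partial\Omega$. Using (2.4),
$$\begin{aligned}\Gamma&=\int\big(|\nabla^2\phi|^2+(\mathrm{Ric}+2W)(\nabla\phi,\nabla\phi)\big)d\mu\\&\ge\|\nabla f\|^2+2\kappa-\frac2\beta(4D\|\nabla f\|+2)\ \ge\ 2\kappa-\frac8\beta .\end{aligned}$$

(b) For $\psi\in C_c^\infty$, apply (2.4) on the domains of Lemma 1 and pass to the limit. Then use density and Fatou's lemma. ∎

## 4. Small domains: proof of Theorem A(2)

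There are smooth uniformly convex Euclidean domains with $D^2\Gamma$ arbitrarily close to $3\pi^2$, obtained by approximating thin boxes. Small copies of them in normal coordinates are convex in $M$. So the limit in A(2) is at most $3\pi^2$.

Suppose it is smaller. Then there are $(\Omega_j,V_j)$ with $D_j\to0$ and $D_j^2\Gamma_j\le\gamma<3\pi^2$. Adding $Nd(p_j,\cdot)^2$ to $V_j$, with $p_j\in\Omega_j$, changes the gap by at most $ND_j^2$. So, using Lemma 1 and increasing $\gamma$ slightly, we may assume the hypotheses of Theorem 3 with $\kappa=0$.

Rescale so that $\Omega_j$ has diameter one, and use normal coordinates at $p_j$. The metrics converge smoothly to the Euclidean metric. Along a subsequence, the ground state measures $\mu_j$ converge weakly to a probability measure $\mu$ whose support has diameter at most one. The entropy inequalities of Lemma 2 are scale invariant, and they hold for $\mu_j$ with $\eta_j=D_j^2/\beta\to0$.

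**Step 1: $\mu$ is log-concave.** Let $A_0,A_1$ be compact sets of positive $\mu$-measure. Apply (2.2) to $\mu_j$ conditioned on their open $\varepsilon$-neighbourhoods. For large $j$, the interpolant is concentrated within $2\varepsilon$ of $(1-t)A_0+tA_1$. Letting $j\to\infty$ and then $\varepsilon\to0$ gives
$$\mu((1-t)A_0+tA_1)\ge\mu(A_0)^{1-t}\mu(A_1)^t .$$
By Borell's theorem [Bo], after a rigid motion, $\mu=e^{-2w}dx$ on a bounded open convex subset $K$ of a subspace $\mathbb R^k$, with $w$ convex. In particular $w$ is bounded below. Set
$$\mathcal H=\Big\{f\in H^1_{\rm loc}(K):\int(f^2+|\nabla f|^2)\,d\mu<\infty\Big\}.$$

Restrictions of functions in $C^\infty(\mathbb R^k)$ are dense in $\mathcal H$. Indeed, suppose $0\in K$. Then $w(sx)\le w(x)+C$ for $\frac12\le s\le1$. So the dilations $f\mapsto f(s\,\cdot)$ are uniformly bounded on $L^2(\mu)$ and converge strongly to the identity as $s\uparrow1$. A dilated function in $\mathcal H$ is $H^1$ near $\overline K$, and can be mollified.

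**Step 2: compactness.** *Suppose $f_j\in H^1(\mu_j)$, $\|f_j\|=1$ and $\limsup\|\nabla f_j\|\le a$. Then along a subsequence $f_j^2\mu_j\to f^2\mu$, where $f\in\mathcal H$ and $\int|\nabla f|^2d\mu\le a^2$. Moreover the entropies converge.*

The use of entropy for this purpose follows [GMS]. Let $\rho_j=f_j^2\mu_j\to\rho$. By (2.4) and joint lower semicontinuity of entropy, $\rho=F\mu$ has finite entropy.

Let $\rho'=\chi\mu$ be a probability measure with $\chi$ positive and continuous. Applying (2.3) with target the normalization of $\chi\mu_j$ gives
$$\operatorname{Ent}_\mu\rho\le\liminf\operatorname{Ent}_{\mu_j}\rho_j\le\limsup\operatorname{Ent}_{\mu_j}\rho_j\le\operatorname{Ent}_\mu\rho'+2a\,\mathcal W_2(\rho,\rho').$$
By approximation this holds for all $\rho'$ of finite entropy. Taking $\rho'=\rho$ shows that the entropies converge.

Next take $\rho'=(\mathrm{id}+\varepsilon\xi)_\#\rho$ with $\xi\in C_c^\infty(K;\mathbb R^k)$, and let $\varepsilon\to0$ from both sides. We get
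$$\Big|\int F\operatorname{div}(e^{-2w}\xi)\,dx\Big|\le2a\|\xi\|_{L^2(\rho)} .$$
Thus $\nabla F=FY$ for a field $Y$ with $\|Y\|_{L^2(\rho)}\le2a$. So $f=\sqrt F$ has the required properties.

Apply this to the normalized positive and negative parts $f_j^\pm$ of the quotient of the second and first eigenfunctions, and to $(f_j^++f_j^-)/\sqrt2$. All three have energy at most $\gamma$. The entropy of the third is the average of the other two minus $\log2$, and this identity passes to the limit. For $s,t\ge0$ we have $(s+t)\log(s+t)\ge s\log s+t\log t$, with equality only if $st=0$. We therefore obtain
$$f^\pm\in\mathcal H,\qquad f^+f^-=0,\qquad\int(f^\pm)^2d\mu=1,\qquad\int|\nabla f^\pm|^2d\mu\le\gamma. \tag{4.1}$$
In particular $k\ge1$.

**Step 3: a family of convex functions.** For $\kappa\ge1$ and $a\in\mathbb R^k$ define
$$\Lambda_\kappa(a)=\inf\Big\{\int(|\nabla f|^2+\kappa^2|x-a|^2f^2)\,d\mu:\ f\in\mathcal H,\ \int f^2d\mu=1\Big\}.$$
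We claim that $\Lambda_\kappa$ is convex.

The same infimum for $\mu_j$ is
$$\Lambda_{\kappa,j}(a)=\lambda_1(V_j+\kappa^2|x-a|^2)-\lambda_1(V_j).$$
We have $\Lambda_{\kappa,j}\to\Lambda_\kappa$ pointwise. Smooth test functions give the upper bound, and Step 2 gives the lower bound.

Let $\lambda_i,v_i$ be the eigenvalues and orthonormal eigenfunctions for the potential $V_j+\kappa^2|x-a|^2$. For any $\kappa'\in(0,\kappa)$ and large $j$, Corollary 4(a) applies in the original scale with parameter $\kappa'/D_j^2$. Hence $\lambda_2-\lambda_1\ge2\kappa-o(1)$, locally uniformly in $a$.

For a unit vector $e$ put $c_i=\int(x\cdot e)v_1v_i$. By (2.1), $\sum(\lambda_i-\lambda_1)c_i^2=1+o(1)$. Second order perturbation theory gives
$$\partial_e^2\Lambda_{\kappa,j}=2\kappa^2-8\kappa^4\sum_{i\ge2}\frac{c_i^2}{\lambda_i-\lambda_1}\ge2\kappa^2-\frac{8\kappa^4(1+o(1))}{(\lambda_2-\lambda_1)^2}\ge-o(1).$$
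The claim follows.

**Step 4: the limit potential is convex.** We show that, as $\kappa\to\infty$,
$$\Lambda_\kappa-k\kappa\to|\nabla w|^2-\Delta w\quad\text{in distributions on }K. \tag{4.2}$$

Let $a\in K''\Subset K'\Subset K$, and let $b=1_{K'}\nabla w$, a bounded field on $\mathbb R^k$. For $f$ supported in $K'$, the substitution $\psi=fe^{-w}$ turns the form defining $\Lambda_\kappa(a)$ into
$$q(\psi)=\int_{\mathbb R^k}|\nabla\psi+b\psi|^2+\kappa^2|x-a|^2\psi^2 .$$

Both $\Lambda_\kappa(a)$ and the infimum of $q$ over all normalized $\psi$ are $O(\kappa)$. So near-minimizers have mass $O(1/\kappa)$ outside any fixed neighbourhood of $\overline{K''}$. Localize them with a fixed partition $\chi_1^2+\chi_2^2=1$, where $\chi_1$ is supported in $K'$ and equals $1$ near $\overline{K''}$. The localization error is $O(1/\kappa)$, and the $\chi_2$ part has Rayleigh quotient at least $c\kappa^2$. Hence both infima are within $O(1/\kappa)$ of the infimum over functions supported in $K'$. It therefore suffices to compute $\inf q$.

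Let $G=(\kappa/\pi)^{k/4}e^{-\kappa|x-a|^2/2}$. Write a normalized $\psi$ as $\alpha G+\phi$ with $\phi\perp G$. Since $\int\psi\nabla\psi=0$,
$$q(\psi)-k\kappa=q_0+B(\psi,\psi),\qquad B(\psi,\psi)=\int|b|^2\psi^2+2\psi\nabla\psi\cdot(b-b(a)).$$
Here $q_0=\int|\nabla\phi|^2+(\kappa^2|x-a|^2-k\kappa)\phi^2$. The gap of the harmonic oscillator gives $q_0\ge c\int(|\nabla\phi|^2+\kappa\phi^2)$.

Put $\omega^2=\int|b-b(a)|^2(G^2+\kappa^{-1}|\nabla G|^2)$. By Cauchy–Schwarz,
$$|B(\psi,\psi)-B(G,G)|\le C(\omega+\kappa^{-1/2})\sqrt{q_0}+C\kappa^{-1/2}q_0 .$$
Therefore
$$\Lambda_\kappa(a)-k\kappa=B(G,G)+O(\omega^2+1/\kappa).$$
As a function of $a$, $B(G,G)$ is a Gaussian mollification of $|b|^2-\operatorname{div}b$. Also $\omega$ is bounded and tends to $0$ at Lebesgue points of $b$. This proves (4.2).

Convex functions that converge in distributions converge locally uniformly. So $V_\infty=|\nabla w|^2-\Delta w$ is a convex function on $K$, and $v=e^{-w}$ solves $\Delta v=V_\infty v$. Moreover the functions $\Lambda_\kappa-k\kappa$ are convex on all of $\mathbb R^k$ and uniformly bounded on a ball. Hence, for large $\kappa$,
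$$\Lambda_\kappa-k\kappa\ge-C\quad\text{on bounded subsets of }\mathbb R^k. \tag{4.3}$$

**Step 5: the Dirichlet condition survives.** Extend $w$ lower semicontinuously to $\overline K$, and suppose $w(x_0)<\infty$ for some $x_0\in\partial K$. Let $T=\bigcup_{s>0}s(K-x_0)$, a proper open convex cone. For $y\in T$, convexity gives $w(x_0+sy)\to w(x_0)$ as $s\downarrow0$.

Fix $y_0\in T$, put $a_\kappa=x_0+y_0/\sqrt\kappa$, and use the test function $e^{-\kappa|x-a_\kappa|^2/2}$. Dominated convergence gives
$$\limsup_{\kappa\to\infty}\frac{\Lambda_\kappa(a_\kappa)}\kappa\le\frac{\int_T2|y-y_0|^2e^{-|y-y_0|^2}dy}{\int_Te^{-|y-y_0|^2}dy}<k .$$
The strict inequality holds because $(y-y_0)e^{-|y-y_0|^2}$ has positive outward flux through $\partial T$. This contradicts (4.3). Hence $v\to0$ at $\partial K$.

Since $\Delta v\ge-C$, we can compare $v$ with $Ct(1-t)$, where $t$ is the distance to a supporting hyperplane. This gives $v\le C\,d(\cdot,\partial K)$. Cutting off smooth functions near $\partial K$ now shows that $C_c^\infty(K)$ is dense in $\mathcal H$.

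**Step 6: conclusion.** For $f\in C_c^\infty(K)$,
$$\int|\nabla(fv)|^2+V_\infty(fv)^2\,dx=\int|\nabla f|^2d\mu .$$
So $\lambda_1(K',V_\infty)\ge0$ for every smooth convex $K'\Subset K$. The Euclidean gap theorem [AC] then gives $\lambda_2(K',V_\infty)\ge3\pi^2$. On the other hand, (4.1), density and the min-max principle give $\lambda_2(K',V_\infty)<3\pi^2$ for large $K'$. This contradiction proves A(2). ∎

## 5. All domains: proof of Theorem A(1)

By A(2), there is $r_0\le D_0$ such that $\Gamma\ge1$ whenever $D\le r_0$. Again by A(2), it suffices to prove $\Gamma(\Omega,V)\ge c(M)$ for all convex $\Omega$ and $V$.

Write $\lambda=\lambda_1(\Omega,V)$. For a small $\sigma=\sigma(M)\le r_0/10$, put $\delta=\sigma/1000$ and define the local energy
$$E(x)=\lambda_1(\Omega\cap B(x,\delta),V)-\lambda\in[0,\infty].$$
We first show that two regions of low energy cannot be separated by a high barrier.

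**Lemma 5.** *For $\sigma$ small there is $C_2(M)$ with the following property. If $\sigma\le d(x,y)\le3\sigma$, then some $z$ satisfies $d(z,x),d(z,y)\le\frac23d(x,y)$ and*
$$E(z)\le\tfrac34\max\{E(x),E(y)\}+\tfrac14\min\{E(x),E(y)\}+C_2 .$$

*Proof.* We may assume that $E(x)$ and $E(y)$ are finite. Use normal coordinates $\xi=(\xi_1,\xi')$ at the midpoint, rescaled so that $x=-e_1$ and $y=e_1$. Let $\varepsilon=1/100$.

For small $\sigma$ the rescaled metric is $C^1$-close to the Euclidean one. So the ellipsoid $\mathcal E=\{\xi_1^2/4+|\xi'|^2/\varepsilon^2<1\}$ and the functions $\ell_\pm=\pm\xi_1+\varepsilon|\xi|^2$ are convex. Also $\mathcal E$ contains $B(x,\delta)$ and $B(y,\delta)$, and it has diameter at most $r_0$.

Let $v_\tau$ be the ground state on $\Omega\cap\mathcal E$ of the convex potential
$$V_\tau=V+|\tau|\,\ell_{\operatorname{sign}\tau}.$$
As $\tau\to\pm\infty$, its mass concentrates where $\ell_\pm$ is close to its infimum, which is negative. By continuity, for some $\tau$ exactly half of the mass lies in $\{\xi_1<0\}$. By symmetry we may assume $\tau\ge0$.

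The slab $\{|\xi_1|<\varepsilon\}$ has mass $p\ge c(M)$. Indeed, if $p\le\frac14$, then the truncation of $\xi_1$ to $[-\varepsilon,\varepsilon]$ has variance at least $\varepsilon^2/2$ and energy at most $Cp$, while the gap is at least $1$.

Hence some ball $B(z,\delta/2)$, with $z\in\mathcal E$ in the slab, has mass at least $c(M)$. This $z$ satisfies the distance conditions. Cut $v_\tau$ off inside $B(z,\delta)$, where $\ell_+\ge-2\varepsilon$. By (2.1),
$$\lambda+E(z)-2\varepsilon\tau\le\lambda_1(\Omega\cap\mathcal E,V_\tau)+C_2 .$$
Test functions in the balls at $x$ and $y$ give
$$\lambda_1(\Omega\cap\mathcal E,V_\tau)-\lambda\le\min\{E(x)-(1-2\varepsilon)\tau,\ E(y)+(1+2\varepsilon)\tau\}.$$
Averaging the two bounds with weights $\frac34$ and $\frac14$ gives $E(z)\le\frac34E(x)+\frac14E(y)+C_2$. ∎

A *chain of level $T$* is a sequence $p_0,\dots,p_k$ with $d(p_{i-1},p_i)\le\sigma$ and $E(p_i)\le T$.

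**Lemma 6.** *There are $P(M)$ and $C_3(M)$ such that any two points with $E\le T_0<\infty$ are joined by a chain of level $T_0+C_3$ with at most $P$ steps.*

*Proof.* Since $\Omega$ is connected, there is a chain of some finite level $T\ge T_0$. In a shortest subchain the points $p_0,p_2,p_4,\dots$ are $\sigma$-separated. So we may always assume $k\le P(M)$.

We construct points $q_i$ with $d(q_i,p_i)\le2\sigma$, starting from $q_0=p_0$. Given $q_{i-1}$, we have $d(q_{i-1},p_i)\le3\sigma$. If this distance is at most $2\sigma$, put $q_i=q_{i-1}$. Otherwise let $q_i$ be given by Lemma 5 for the pair $q_{i-1},p_i$. By induction,
$$E(q_i)\le T-4^{-i}(T-T_0)+iC_2 .$$

The sequence $q_0,\dots,q_k,p_k$ has steps of length at most $2\sigma$. Subdivide the steps longer than $\sigma$ using Lemma 5, and repeat this once. The result is a chain with the same endpoints, of level
$$T-4^{-P}(T-T_0)+(P+2)C_2.$$
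So the infimum of the possible levels is at most $T_0+4^P(P+2)C_2$. ∎

Now suppose that $\Gamma(\Omega_j,V_j)\to0$. We suppress the index $j$, and norms are now those of $L^2(M)$. For sequences of nonnegative functions, write $\psi\prec\phi$ if
$$\lim_{A\to\infty}\limsup_{j\to\infty}\|(\psi-A\phi)_+\|=0 .$$
This relation is transitive. It is preserved by the positive contractions $P_t=e^{-t(-\Delta+V-\lambda)}$ on $\Omega$.

Let $\phi^\pm$ be the normalized positive and negative parts of a second eigenfunction. Then $Q(\phi^\pm)-\lambda=\Gamma$, so $\|P_t\phi^+-\phi^+\|^2\le t\Gamma\to0$. Consequently, for fixed $t$,
$$\psi\prec\phi^+\quad\Longrightarrow\quad P_t\psi\prec\phi^+. \tag{5.1}$$

Choose balls $B(x^\pm,\delta/2)$ that carry mass at least $c(M)$ of $(\phi^\pm)^2$. Cut $\phi^\pm$ off inside $B(x^\pm,\delta)$ and normalize. By (2.1), the resulting functions $\psi^\pm$ satisfy $Q(\psi^\pm)\le\lambda+C$.

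Join $x^+$ to $x^-$ by Lemma 6, and pass to a subsequence on which the number $k\ge1$ of steps is constant. We obtain normalized nonnegative functions $\psi_i\in H_0^1(\Omega\cap B(p_i,\delta))$ with
$$Q(\psi_i)\le\lambda+C,\qquad\psi_0=\psi^+,\qquad\psi_k=\psi^- .$$
Clearly $\psi_0\prec\phi^+$. We show that $\psi_i\prec\phi^+$ implies $\psi_{i+1}\prec\phi^+$.

Let $H'=-\Delta+V+Nd(p_i,\cdot)^2$ on $\Omega\cap B(p_i,2\sigma)$. Let $v$ be its ground state and $\lambda'\in[\lambda,\lambda+C]$ its first eigenvalue. For $\psi=\psi_i$ or $\psi_{i+1}$, Corollary 4(b) gives
$$\int_{\{\psi>Av\}}\psi^2\le C/\log A\qquad(A>1).$$
Hence $\psi_{i+1}\prec v$ and $\int\psi_iv\ge c>0$.

Since $H'$ has gap at least $1$,
$$\Big\|e^{-t(H'-\lambda')}\psi_i-v\int\psi_iv\Big\|\le e^{-t}.$$
Monotonicity of the heat semigroup in the domain and the potential gives $e^{-t(H'-\lambda')}\psi_i\le e^{Ct}P_t\psi_i$. Therefore
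$$\|(cv-e^{Ct}P_t\psi_i)_+\|\le e^{-t}.$$
As $t$ is arbitrary, (5.1) gives $v\prec\phi^+$. Thus $\psi_{i+1}\prec\phi^+$.

By induction, $\psi^-\prec\phi^+$. This is impossible, because $\psi^-\phi^+=0$ and $\|\psi^-\|=1$. Theorem A is proved. ∎

## 6. Failure of log-concavity: proof of Theorem B

We construct a convex domain with an edge along which the tangent cone is, in a spectral sense, narrowest in the middle.

By Schur's lemma there are a point $p$ and a unit vector $e\in T_pM$ such that $R_e$ is not a multiple of $g$ on $e^\perp$. Put $d=n-2$. Let $k_0,k_1,\dots,k_d$ be the eigenvalues of $R_e$ on $e^\perp$, with $k_0$ the largest. Choose $\eta>0$ so small that the numbers $b_i=k_0-k_i-\eta$ satisfy $\sum_{i=1}^db_i>0$.

Take Fermi coordinates $(s,y)$ along the geodesic in direction $e$, with $y=(z,x_1,\dots,x_d)$ corresponding to the eigenvectors. For a large constant $A$ put
$$X_i=(1-\tfrac12b_is^2)x_i,\qquad Z=z-A(|y|^2+s^4),\qquad F=\frac{|X|}{\sqrt d}-Z .$$

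**Step 1: $\Omega=\{F<0\}\cap B(p,\rho)$ is convex for small $\rho$.** Along a unit speed geodesic near $p$,
$$\ddot s=O(|y|),\qquad\ddot y_i=-k_iy_i\dot s^2+O(\theta),\qquad\theta:=|y|(|s|+|y|+|\dot y|).$$
It follows that
$$\ddot X=-(k_0-\eta)X\dot s^2+O(\theta+|s\dot s||\dot y|),$$
with constants independent of $A$, and that
$$\ddot Z\le-k_0Z\dot s^2-2A|\dot y|^2-11As^2\dot s^2+C_A\theta .$$
For large $A$ we obtain, in the sense of distributions,
$$\ddot F\ge\Big(-k_0F+\frac{\eta|X|}{\sqrt d}\Big)\dot s^2+|\dot y|^2+s^2\dot s^2-C_A\theta .$$

Fix such an $A$. Near $p$ we have $|y|\le C(|X|+|F|+s^4)$ and $\dot s^2+|\dot y|^2\ge\frac12$. So in a small enough ball,
$$\ddot F\ge-C|F|+c|y|+\tfrac12|\dot y|^2-C\theta\ge-C|F|.$$
By Sturm comparison, $F\le0$ on a short geodesic if $F\le0$ at its ends. Hence $\{F\le0\}\cap B(p,\rho)$ is convex, and so is its interior $\Omega$.

**Step 2: regularity along the edge.** Use the coordinates $(s,Y)$, where $Y=(Z,X)$, and put $r=|Y|$. Near $p$, $\Omega$ is the product of an interval and the cone $\mathcal C=\{|X|<\sqrt d\,Z\}$. The polynomial
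$$h=Z^2-|X|^2/d$$
is harmonic in $Y$, positive in $\mathcal C$, and zero on $\partial\mathcal C$.

On the edge $Y=0$ we have $x=0$ and $z=O(s^4)$. Computing $\langle dY_i,dY_j\rangle$ there gives
$$\mathcal L:=\Delta+\lambda_1=\Delta_Y-s^2\sum b_i\partial_{X_i}^2+\sum a_{ij}\partial_{Y_i}\partial_{Y_j}+\mathcal L'. \tag{6.1}$$
All coefficients are smooth, $a_{ij}=O(r+s^4)$, and each term of $\mathcal L'$ contains at most one $Y$-derivative.

We claim that near $p$, for $l\le4$ and all $i$,
$$|\partial^i\partial_s^lu|\le C_ir^{3/2-i}, \tag{6.2}$$
where $\partial^i$ denotes any coordinate derivative of order $i$.

The least Dirichlet exponent of $\mathcal C$ is $2$. Solving a Dirichlet problem on its spherical cross-section therefore gives a function $\Psi(Y)\asymp r^{3/2}$, homogeneous of degree $\frac32$, with $\Delta_Y\Psi=-r^{-1/2}$. Near $p$,
$$\mathcal L\big(\Psi+(s-s_0)^2\big)\le-\tfrac12r^{-1/2}.$$

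We argue by induction on $l$. The function $\partial_s^lu$ is continuous up to the boundary and vanishes there. For $l\ge1$, continuity at the edge follows from (6.2) for $l-1$. Commuting $\partial_s^l$ with $\mathcal L$ gives $\mathcal L\partial_s^lu=O(r^{-1/2})$. The maximum principle holds for $\mathcal L$ on small sets, so
$$|\partial_s^lu|\le C\big(\Psi+(s-s_0)^2\big)$$
for every small $s_0$. Taking $s_0=s$ gives (6.2) for $i=0$. Rescaled Schauder estimates give the other cases.

**Step 3: asymptotics on the slice $s=0$.** Put $u_l=\partial_s^lu(0,\cdot)$. By (6.1) and (6.2),
$$\Delta_Yu_0=O(r^{1/2}),\qquad\Delta_Yu_1=O(r^{1/2}),\qquad\Delta_Yu_2=2\sum b_i\partial_{X_i}^2u_0+O(r^{1/2}).$$
Here and below, the error bounds are stable under the derivatives $r\partial_Y$.

We use the standard expansion at a conical point [Ko] in the following form. If $v=O(r^{3/2})$ vanishes on $\partial\mathcal C$ and $\Delta_Yv=O(r^\alpha)$ with $\alpha>0$, then $v=ch+O(r^{2+\alpha'})$ for some constant $c$ and some $\alpha'>0$. Thus, for some $\alpha\in(0,\frac12)$,
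$$u_0=c_0h+O(r^{2+\alpha}),\qquad u_1=O(r^2).$$

We check that $c_0>0$. For small $\varepsilon>0$ let
$$H=(Z-s^2)^2-(1+\varepsilon)|X|^2/d,\qquad U=\{H>0,\ s^2<Z<r_1\}.$$
For small $r_1$ we have $U\subset\Omega$, and $\Delta H\ge-3\varepsilon$ and $|\nabla H|^2\ge3H$ on $U$. Hence $\mathcal LH^{1+\varepsilon}\ge0$. The part of $\partial U$ where $H\ne0$ is relatively compact in $\Omega$, so $u\ge cH^{1+\varepsilon}$ on $U$. In particular $u_0(Z,0)\ge cZ^{2+2\varepsilon}$. Taking $2\varepsilon<\alpha$ gives $c_0>0$.

It follows that $\Delta_Yu_2=-\gamma+O(r^\alpha)$, with $\gamma=4c_0\sum b_i/d>0$. We also have $\Delta_Y(h\log r)=(n+1)h/r^2$. Choose $c_2>0$ so that $-\gamma+c_2(n+1)h/r^2$ is orthogonal to $h$ on the cross-section. By the Fredholm alternative, this function is the Laplacian of a function that is homogeneous of degree two and vanishes on $\partial\mathcal C$. The conical expansion now gives
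$$u_2=c_2\,h\log(1/r)+O(r^2).$$

**Step 4: conclusion.** At the point $(s,Z,X)=(0,r,0)$ we have $\partial_Zu=(2c_0+o(1))r$, $\partial_su=O(r^2)$ and $\nabla u=O(r)$. So there is a vector $\xi=\partial_s+O(r)\partial_Z$ with $du(\xi)=0$.

The field $\nabla_{\partial_s}\partial_s$ vanishes at $p$, so the Christoffel term in $\nabla^2u(\xi,\xi)$ is $O(r^2)$. Also $\partial_Z\partial_su=O(r)$ and $\partial_Z^2u=O(1)$. Hence, for small $r$,
$$\nabla^2u(\xi,\xi)=c_2r^2\log(1/r)+O(r^2)>0 .$$
So $u$ has a strict local minimum along a geodesic, and one of its superlevel sets is not convex.

This failure is a strict inequality between three values of $u$. If $\sec\ge0$, it persists on the large members of the exhaustion in Lemma 1, whose proof is local. ∎

## 7. The constant depends on the metric: proof of Theorem C

As in [BC+, KN], we build a domain with two wells. Here the barrier between them is created by variation of the curvature.

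**Step 1: the cross-sections.** Let $u_0$ and $\lambda_0$ be the ground state and first eigenvalue of the Euclidean unit disc. Put
$$t(x)=\int\big((\partial_xu_0)^2-(\partial_yu_0)^2-\lambda_0u_0^2\big)\,dy,$$
integrated over the vertical chord at $x$. This function is even. It is positive for $|x|<1$ close to $1$, because at $(\pm1,0)$ the integrand equals $(\partial_xu_0)^2>0$.

Choose a smooth even $\varphi$ with $\varphi''<0$ and $\int\varphi''t\,dx<0$, by concentrating $\varphi''$ where $t>0$. Then $J(s)=\int\varphi(x+s)t(x)\,dx$ is even and $J''(0)<0$. Fix $s_0\in(0,1)$ with $J(s_0)<J(0)$.

For small $\varepsilon>0$, the metric $dx^2+(1+\varepsilon\varphi(x))^2dy^2$ has positive curvature on $|x|\le10$. On its product with a line put
$$F(x,y,s)=(x-s)^2+y^2+\varepsilon^{3/2}s^2 .$$
Along geodesics in the region $|x|,|y|\le10$, $|s|\le1$,
$$\tfrac12\ddot F=(\dot x-\dot s)^2+\dot y^2+\varepsilon^{3/2}\dot s^2+O(\varepsilon)(\dot y^2+|\dot x\dot y|).$$
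So $F$ is strictly convex there for small $\varepsilon$.

Let $\nu(s)$ be the first eigenvalue of the slice $\{F(\cdot,\cdot,s)<1\}$. The first variation of the Rayleigh quotient gives
$$\nu(s)=\lambda_0+\varepsilon J(s)+o(\varepsilon).$$
Fix $\varepsilon$ small, so that $\nu(s_0)<\nu(0)$. Then fix $c>0$ and $s_1\in(0,s_0/2)$ with $\nu\ge\nu(s_0)+2c$ on $[-2s_1,2s_1]$.

**Step 2: a small gap.** Stretching the line factor preserves geodesics. So $F(x,y,s/L)$ is also strictly convex, and we put
$$\Omega_L=\{F(x,y,s/L)<1,\ |s|<s_0L\}.$$
Its diameter is $O(L)$. Product test functions give $\lambda_1(\Omega_L)\le\nu(s_0)+c$ for large $L$.

Let $\chi$ be a cutoff in $s$ that is supported in $|s|\le2s_1L$ and equals $1$ on $|s|\le s_1L$. The slice eigenvalue bound and (2.1) give
$$c\int\chi^2u^2\le\int|\nabla\chi|^2u^2\le CL^{-2}.$$
Let $\zeta$ be the truncation of $s/(s_1L)$ to $[-1,1]$. By the symmetry $(x,s)\mapsto(-x,-s)$, the function $\zeta u$ is orthogonal to $u$. Applying (2.1) to it gives $\Gamma(\Omega_L,0)\le CL^{-4}$.

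The same bound holds for $\Omega_L\times(-1,1)^{n-3}$. This domain has a smooth strictly convex exhaustion function $\Phi$, namely the sum of the logarithmic barriers of its defining inequalities. So there is a sublevel set $U$ of $\Phi$ with $D^2\Gamma(U,0)\le CL^{-2}$.

**Step 3: closing up.** Give $y$ the period $20\pi$. For small $\varepsilon$, the band $|x|\le10$ is part of a closed positively curved surface of revolution $\Sigma\subset\mathbb R^3$. Minimizing geodesics of $\Sigma\times\mathbb R^{n-2}$ between points of $\overline U$ stay in $|x|,|y|\le10$, and hence in $\overline U$.

Write $\Sigma=\{f=0\}$, where $f$ has positive definite Hessian on the enclosed body. The hypersurfaces
$$M_\delta=\{(\mathsf x,\mathsf s)\in\mathbb R^3\times\mathbb R^{n-2}:f(\mathsf x)+\delta^2|\mathsf s|^2=0\}$$
are spheres with $\sec>0$. They converge smoothly on compact sets to $\Sigma\times\mathbb R^{n-2}$ as $\delta\to0$.

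For small $\delta$, minimizing geodesics of $M_\delta$ between points of $\overline U$ lie in a fixed compact neighbourhood of $\overline U$ on which $\Phi$ remains strictly convex. So $U$ is a smooth strictly convex domain of $M_\delta$, and $D^2\Gamma\le2CL^{-2}$. Take $L$ large, then $\delta$ small, and rescale so that $\sec\ge1$. ∎

## References

[AC] B. Andrews, J. Clutterbuck, Proof of the fundamental gap conjecture, *J. Amer. Math. Soc.* 24 (2011).

[AL] S. Aryan, M. B. Law, Concavity for elliptic and parabolic equations in locally symmetric spaces with nonnegative curvature, arXiv:2403.16783.

[BC+] T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei, V.-M. Wheeler, The vanishing of the fundamental gap of convex domains in $\mathbb H^n$, *Ann. Henri Poincaré* 23 (2022).

[BL] H. J. Brascamp, E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.* 22 (1976).

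[Bo] C. Borell, Convex measures on locally convex spaces, *Ark. Mat.* 12 (1974).

[CG] J. Cheeger, D. Gromoll, On the structure of complete manifolds of nonnegative curvature, *Ann. of Math.* 96 (1972).

[Ch] G. Cho, Log-concavity and fundamental gaps on complex projective domains, arXiv:2610.35431.

[CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, A Riemannian interpolation inequality à la Borell, Brascamp and Lieb, *Invent. Math.* 146 (2001).

[DSW1] X. Dai, S. Seto, G. Wei, Fundamental gap estimate for convex domains on sphere: the case $n=2$, arXiv:1803.01115.

[DSW2] X. Dai, S. Seto, G. Wei, Fundamental gap comparison, in *Surveys in Geometric Analysis 2018* (2019).

[GMS] N. Gigli, A. Mondino, G. Savaré, Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows, *Proc. London Math. Soc.* 111 (2015).

[GW] R. E. Greene, H. Wu, $C^\infty$ convex functions and manifolds of positive curvature, *Acta Math.* 137 (1976).

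[Hs] J.-L. Hsu, Strict log-concavity of first Dirichlet eigenfunctions under symmetry in $\mathbb{CP}^n$, arXiv:2610.00716.

[HW] C. He, G. Wei (with an appendix by Q. S. Zhang), Fundamental gap of convex domains in the spheres, *Amer. J. Math.* 142 (2020).

[KN] G. Khan, X. H. Nguyen, Negative curvature constricts the fundamental gap of convex domains, arXiv:2211.06404.

[KNTW] G. Khan, X. H. Nguyen, M. Tuerkoen, G. Wei, Log-concavity and fundamental gaps on surfaces of positive curvature, arXiv:2211.06403.

[Ko] V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, *Trudy Moskov. Mat. Obshch.* 16 (1967).

[KST] G. Khan, S. Saha, M. Tuerkoen, Concavity properties of solutions of elliptic equations under conformal deformations, arXiv:2403.03200.

[KTW] G. Khan, M. Tuerkoen, G. Wei, Modulus of concavity and fundamental gap estimates on surfaces, arXiv:2306.06053.

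[LS] M. Langford, J. Scheuer, Concavity of solutions to degenerate elliptic equations on the sphere, *Comm. Partial Differential Equations* 46 (2021).

[LW] Y. I. Lee, A. N. Wang, Estimate of $\lambda_2-\lambda_1$ on spheres, *Chinese J. Math.* 15 (1987).

[OSW] K. Oden, C.-J. Sung, J. Wang, Spectral gap estimates on compact manifolds, *Trans. Amer. Math. Soc.* 351 (1999).

[OV] F. Otto, C. Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, *J. Funct. Anal.* 173 (2000).

[PS] R. S. Phillips, L. Sarason, Elliptic-parabolic equations of the second order, *J. Math. Mech.* 17 (1968).

[SWW] S. Seto, L. Wang, G. Wei, Sharp fundamental gap estimate on convex domains of sphere, *J. Differential Geom.* 112 (2019).

[SWYY] I. M. Singer, B. Wong, S.-T. Yau, S. S.-T. Yau, An estimate of the gap of the first two eigenvalues in the Schrödinger operator, *Ann. Scuola Norm. Sup. Pisa* 12 (1985).

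[Vi] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.

[Xi] Y. Xia, Log-concavity of first Dirichlet eigenfunctions on $\mathbb{CP}^2$, arXiv:2609.22659.
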